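\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{ThmIntro}{Theorem}
\newtheorem{CoroIntro}[ThmIntro]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Out}{Out}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Rc}{\mathcal R}
\newcommand{\mk}{\mathfrak m}
\newcommand{\tPhi}{\widetilde\Phi}

\begin{document}

\title{Isospectral families in higher Teichm\"uller spaces}
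\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of Hitchin representations of a closed surface group with a given unmarked Hilbert length spectrum, up to conjugation and change of marking, is bounded in terms of the genus and the dimension alone. More generally, isospectral pairs of $\Theta$-positive representations form finitely many families. The proof rests on a reduction theory for geodesic currents.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{length spectrum} of a closed hyperbolic surface is the list of lengths of its primitive closed geodesics, with multiplicities but with no record of which curve has which length. Wolpert \cite{Wol} showed that it determines a generic surface, and Vign\'eras \cite{Vig} and Sunada \cite{Sun} showed that there are exceptions. By a theorem of McKean \cite{McK}, only finitely many surfaces share a given spectrum. McKean's argument uses compactness, and loses control as the surfaces degenerate. Buser proved that the conclusion is nevertheless uniform, and Parlier improved his bound.

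\begin{theorem}[{\cite[Chapter 13]{Bus}, \cite{Par}}]\label{thm:buser}
A family of pairwise non-isometric closed hyperbolic surfaces of genus $g$ with the same length spectrum has at most $g^{154g}$ members.
\end{theorem}

Hyperbolic structures are the simplest instances of Hitchin representations, and of the $\Theta$-positive representations of Guichard--Wienhard \cite{GW} and Guichard--Labourie--Wienhard \cite{GLW}. These also have length spectra. In this paper we answer the question of whether Buser's uniformity survives in higher rank, and we describe the set of all isospectral pairs.

\subsection{A uniform bound for Hitchin representations}
We fix a closed oriented hyperbolic surface $S=\Gamma\backslash\Hb$ of genus $g\geq2$. A \emph{curve} is a primitive unoriented closed geodesic of $S$, and $\Cc$ is the set of curves. The extended mapping class group $\Out(\Gamma)$ acts on $\Cc$.

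The \emph{Hilbert length} of a curve $c$ for a Hitchin representation $\rho\colon\Gamma\to\PSL_d(\Rb)$ is the logarithm of the ratio between the largest and smallest moduli of eigenvalues of $\rho(c)$. The multiset of these numbers is the \emph{Hilbert length spectrum} of $\rho$.

\begin{ThmIntro}\label{thm:hitchin}
For all $g,d\geq2$ there is a constant $C(g,d)$ such that, up to conjugation in $\PGL_d(\Rb)$ and automorphisms of $\Gamma$, at most $C(g,d)$ Hitchin representations $\Gamma\to\PSL_d(\Rb)$ have any given Hilbert length spectrum.
\end{ThmIntro}

For $d=3$, this bounds the number of convex real projective surfaces of genus $g$ whose Hilbert metrics have the same length spectrum.

The proofs of Theorem~\ref{thm:buser} start from a system of curves whose lengths are bounded in terms of the genus. No such system exists when $d\geq 3$: already for $d=3$, the lengths of all curves can tend to infinity simultaneously \cite{Tho}. Moreover, the restriction of a Hitchin representation to a pair of pants can degenerate while its boundary lengths stay bounded \cite{Zha}. We therefore argue differently, at the price of an ineffective constant.

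\subsection{Finitely many isospectral families}
Let $G$ be the identity component of a real semisimple linear algebraic group with a $\Theta$-positive structure. Let $\Pos_\Theta(\Gamma,G)\subset\Hom(\Gamma,G)$ be the set of $\Theta$-positive representations. This setting covers the Hitchin representations into split groups and the maximal representations into Hermitian groups of tube type.

Fix a non-zero combination $\chi$ of the fundamental weights $\omega_\theta$, $\theta\in\Theta$, with non-negative integer coefficients. Writing $\lambda$ for the Jordan projection, set
\[\ell_\rho(c)=\chi\big(\lambda(\rho(c))\big)+\chi\big(\lambda(\rho(c)^{-1})\big).\]
The Hilbert length is the case $G=\PSL_d(\Rb)$, $\chi=\omega_1$. Given $A\subset\Cc$, two representations are \emph{$A$-isospectral} if their length functions take the same values on $A$, with the same multiplicities. When $A=\Cc$ we call them \emph{isospectral}.

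Isospectrality means that $\ell_\rho=\ell_\sigma\circ\pi$ for one of the uncountably many permutations $\pi$ of $\Cc$. Our main result says that finitely many of them suffice.

\begin{ThmIntro}\label{thm:families}
Let $A\subset\Cc$ be invariant under $\Out(\Gamma)$. There are permutations $\pi_1,\dots,\pi_r$ of $A$ with the following property. Two representations $\rho,\sigma\in\Pos_\Theta(\Gamma,G)$ are $A$-isospectral if and only if, after precomposing each of them with an automorphism of $\Gamma$, there is an index $i$ such that
\[\ell_\rho(c)=\ell_\sigma(\pi_i(c))\quad\text{for all }c\in A.\]
In particular, a family of $A$-isospectral representations defines at most $r$ length functions on $A$, up to the action of $\Out(\Gamma)$.
\end{ThmIntro}

One may take for $A$ all curves, the simple curves, or a single orbit.

Call an isospectral pair $(\rho,\sigma)$ \emph{trivial} if $\ell_\rho=\ell_\sigma\circ f$ for some $f\in\Out(\Gamma)$. Let $\Mc$ be the quotient of $\Pos_\Theta(\Gamma,G)$ by conjugation and automorphisms of $\Gamma$.

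\begin{CoroIntro}\label{coro:components}
The non-trivial isospectral pairs form a subset of $\Mc\times\Mc$ with finitely many connected components.
\end{CoroIntro}

For instance, in each genus only finitely many pairs of isospectral, non-isometric hyperbolic surfaces are isolated among such pairs.

\subsection{Reduction theory for geodesic currents}
Each function $\ell_\rho$ is the length function of a geodesic current of full support, and our main tool concerns all such currents. Choose a shortest simple curve, then a shortest simple curve disjoint from it, and so on until a pants decomposition is reached. Then choose a shortest dual curve for each pants curve. We say that the current is \emph{reduced} for the resulting \emph{marking} (see Definition~\ref{def:reduced}).

\begin{ThmIntro}\label{thm:finite}
Let $\mk$ be a marking and $A$ an arbitrary subset of $\Cc$. There is a finite subset $A_0\subset A$ such that, for every current of full support that is reduced for $\mk$, all the shortest elements of $A$ belong to $A_0$.
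\end{ThmIntro}

No bound on lengths or on their ratios is assumed. It is essential that $A$ be arbitrary: we apply the theorem to the curves that remain unmatched while a permutation $\pi_i$ is being constructed, and we know nothing about that set.

Theorem~\ref{thm:finite} also yields an analogue of Siegel sets in every space of $\Theta$-positive representations.

\begin{ThmIntro}\label{thm:siegel}
There is a conjugation invariant semi-algebraic set $\Rc\subset\Pos_\Theta(\Gamma,G)$ such that:
\begin{enumerate}
\item for every $\rho\in\Pos_\Theta(\Gamma,G)$ there is $f\in\Out(\Gamma)$ with $\rho\circ f\in\Rc$;
\item only finitely many $f\in\Out(\Gamma)$ satisfy $\rho\circ f\in\Rc$ for some $\rho\in\Rc$.
\end{enumerate}
\end{ThmIntro}

\subsection{Related works}
For hyperbolic surfaces, Wolpert \cite{Wol} and Buser \cite[Chapter 10]{Bus} study the isospectral locus through the Noetherian property of real analytic sets; see also \cite{BLS} for recent variations on Wolpert's theorem. Their finiteness statements are local in moduli space, or depend on a lower bound for the systole. We borrow the use of Noetherianity from them, and Theorem~\ref{thm:finite} makes it global. Discarding known lengths and looking at the shortest remaining one is the basic step in Parlier's interrogation of spectra \cite{Par}.

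In higher rank, much is known about \emph{marked} length spectra \cite{DK,CD,BCLS,BCL,Twist}. We know of no earlier bound as in Theorem~\ref{thm:hitchin} for any $d\geq3$.

Our reduction is modelled on Minkowski's reduction of quadratic forms. In that setting, Schiemann \cite{Sch} used the finiteness of the possible shortest vectors in a subset of the lattice to compare theta series. For Teichm\"uller space, Maskit \cite{Mas} constructed a fundamental domain by successive choices of shortest curves. The distance associated to a current is taken from Burger--Iozzi--Parreau--Pozzetti \cite{BIPP}.

\subsection{Structure of the paper}
\begin{itemize}
\item Section~\ref{s:prelim} gives background on currents, markings, Nash functions and positive representations.
\item Section~\ref{s:surgery} proves two cut-and-paste inequalities.
\item Section~\ref{s:finite} uses them to prove Theorems~\ref{thm:finite} and~\ref{thm:siegel}.
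\item Section~\ref{s:iso} proves Theorem~\ref{thm:families}, Corollary~\ref{coro:components} and Theorem~\ref{thm:hitchin}.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

The words ``geodesic'', ``convex'' and ``bounded'' always refer to the fixed hyperbolic metric. We use the same letter for a segment of $\Hb$ and its projection to $S$.

\subsection{Geodesic currents}
A \emph{geodesic current} \cite{Bon} is a $\Gamma$-invariant Radon measure $\mu$ on the space of unoriented complete geodesics of $\Hb$. From now on, \emph{all currents have full support}.

For a geodesic $\xi$, let $s_\xi\colon\Hb\to\{-1,0,1\}$ vanish on $\xi$ and take the values $\pm1$ on its two sides. Set
\[d_\mu(x,y)=\frac12\int|s_\xi(x)-s_\xi(y)|\,d\mu(\xi).\]
Since $s_\xi$ is monotone along every geodesic, $d_\mu$ is additive along geodesics. Summing over segments defines the \emph{$\mu$-length} $|\cdot|_\mu$ of a piecewise geodesic path or graph. The $\mu$-length $\ell_\mu(c)$ of a curve $c$ is the intersection number $i(\mu,c)$.

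\begin{lemma}\label{lem:metric}
Let $\mu$ be a current.
\begin{enumerate}
\item The function $d_\mu$ is a $\Gamma$-invariant distance, and $d_\mu(x,y)<d_\mu(x,z)+d_\mu(z,y)$ whenever $z\notin[x,y]$.
\item A closed piecewise geodesic path homotopic to $c$ has $\mu$-length at least $\ell_\mu(c)$.
\item For every $L$, only finitely many curves have $\mu$-length at most $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The integrand satisfies the triangle inequality. If $z\notin[x,y]$, the inequality is strict on the non-empty open set of geodesics strictly separating $z$ from $[x,y]$.

(2) Let $a\in\Gamma$ represent $c$, and let $x$ lie on its axis. For every $y\in\Hb$ and $n\geq1$ we have $n\ell_\mu(c)=d_\mu(x,a^nx)\leq2d_\mu(x,y)+n\,d_\mu(y,ay)$. Divide by $n$ and let $n\to\infty$.

(3) The mass of the geodesics strictly separating two distinct points is positive and lower semi-continuous in these points. By cocompactness, it is bounded below on pairs at hyperbolic distance $1$. Hence curves of bounded $\mu$-length have bounded hyperbolic length.
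\end{proof}

\subsection{Markings}
Put $N=3g-3$, and let $(\gamma_1,\dots,\gamma_N)$ be an ordered pants decomposition. A \emph{dual} of $\gamma_k$ is a simple curve that is disjoint from the other $\gamma_j$ and crosses $\gamma_k$ the least possible positive number of times. This number $m_k$ is $1$ or $2$. A \emph{marking} is a tuple $\mk=(\gamma_1,\dots,\gamma_{2N})$ in which $\gamma_{N+k}$ is a dual of $\gamma_k$.

For $k\leq N$, let $\Ac_k$ be the set of simple curves disjoint from $\gamma_1\cup\dots\cup\gamma_{k-1}$, and let $\Ac_{N+k}$ be the set of duals of $\gamma_k$.

\begin{definition}\label{def:reduced}
A current $\mu$ is \emph{reduced} for $\mk$ if $\gamma_k$ minimizes $\ell_\mu$ on $\Ac_k$ for every $k\leq2N$.
\end{definition}

Each $\Ac_k$ depends only on $\gamma_1,\dots,\gamma_{k-1}$. By Lemma~\ref{lem:metric}(3), every current is therefore reduced for some marking. The duals of $\gamma_k$ form at most two orbits under the Dehn twist along $\gamma_k$, and this twist fixes the duals of the other pants curves. So there are finitely many markings up to $\Out(\Gamma)$. A marking fills $S$, so its stabilizer is finite.

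\subsection{Nash functions}
A \emph{Nash function} is a real analytic semi-algebraic function. Let $X\subset\Rb^n$ be semi-algebraic. We say that a function on $X$ is \emph{Nash} if it extends to a Nash function on some open semi-algebraic neighborhood of $X$. These functions form a ring, so the common zero sets of families of them are the closed sets of a topology, the \emph{Nash topology} of $X$.

\begin{lemma}\label{lem:noether}
The Nash topology is Noetherian. In particular, its closed sets are semi-algebraic, and every subset of $X$ is a finite union of irreducible subsets.
\end{lemma}

\begin{proof}
The set $X$ is a finite union of Nash submanifolds, each Nash diffeomorphic to an open cube \cite[Proposition 2.9.10]{BCR}. The ring of Nash functions on a cube is Noetherian \cite[Theorem 8.7.18]{BCR}. A decreasing sequence of closed sets thus stabilizes on each of these submanifolds.
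\end{proof}

\subsection{Positive representations}
We refer to \cite{GW,GLW} for the definition of $\Theta$-positivity. It is preserved by automorphisms of $\Gamma$, and Hitchin representations are positive with respect to the set of all simple roots \cite{Lab,FG}. Beyond this we only need the following consequence of known results.

\begin{proposition}\label{prop:positive}
The set $\Pos_\Theta(\Gamma,G)$ is semi-algebraic, and:
\begin{enumerate}
\item for every $\rho\in\Pos_\Theta(\Gamma,G)$ there is a current $\mu_\rho$ of full support with $\ell_{\mu_\rho}=\ell_\rho$;
\item for every curve $c$, the function $\rho\mapsto\exp\ell_\rho(c)$ is Nash on $\Pos_\Theta(\Gamma,G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Semi-algebraicity is proved in \cite{FTWZ}. It also follows from the fact that $\Pos_\Theta(\Gamma,G)$ is a union of connected components of $\Hom(\Gamma,G)$ \cite{GLW,BGLPW}. Recall also that positive representations are $\Theta$-Anosov \cite{GLW}.

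(1) By linearity we may assume that $\chi=\omega_\theta$. The cross-ratio associated to $\omega_\theta$ is strictly greater than $1$ on positive quadruples of flags \cite{BGLPW}. So $\rho$ is positively ratioed, and Martone--Zhang \cite{MZ} provide a geodesic current with length function $\ell_\rho$. The mass that it gives to a box of geodesics is the symmetrized logarithm of the cross-ratio of the four corners. This is positive, so the current has full support.

(2) Roots of positive Nash functions are Nash, so we may replace $\chi$ by a multiple. By Tits \cite{Tit}, we may then assume that $\chi$ is the highest restricted weight of a proximal algebraic representation $\tau$. The Anosov property implies that the matrices $\tau(\rho(c))^{\pm1}$ are proximal, and $\exp\ell_\rho(c)$ is the product of their spectral radii. These matrices depend polynomially on $\rho$, and the spectral radius is a Nash function on the open semi-algebraic set of proximal matrices.
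\end{proof}

\section{Two surgery inequalities}\label{s:surgery}

In this section and the next, we fix a marking $\mk$, and ``reduced'' means reduced for $\mk$. We first cut $S$ into annuli. We then show how to extract a short curve from a short graph, and how to shorten a segment that winds around an annulus.

\subsection{Strips and chords}
In each pair of pants $Q$ of the decomposition, choose a figure eight geodesic $\phi_Q$. It has one double point and cuts $Q$ into three annuli, one for each boundary component. Let $\Phi$ be the union of the $\phi_Q$, and $\tPhi\subset\Hb$ its preimage. Then $S\setminus\Phi$ consists of $N$ open annuli with cores $\gamma_1,\dots,\gamma_N$. The components of $\tPhi$ are trees, one in each lift of a pair of pants.

A \emph{strip} is the closure of a component of $\Hb\setminus\tPhi$. Strips are convex, because $\tPhi$ is a locally finite union of complete geodesics. Each strip contains exactly one lift of a pants curve, its \emph{axis}, and the stabilizer of the axis acts cocompactly on it.

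A non-degenerate geodesic segment is \emph{admissible} if it meets $\tPhi$ in a finite set that includes its endpoints. It is a \emph{chord} if it meets $\tPhi$ only at its endpoints. Every admissible segment is a concatenation of chords, and every chord lies in a strip.

\subsection{Essential graphs}
Let $Z$ be a component of the compact surface obtained by cutting $S$ along some of the pants curves. Let $K\subset Z$ be a connected finite union of geodesic segments, and $\Pi_K$ the image of $\pi_1(K)$ in $\pi_1(Z)$. We call $K$ \emph{essential} if $\Pi_K$ is non-trivial and is not conjugate into the fundamental group of a boundary component of $Z$.

\begin{example}\label{ex:arc}
Take a geodesic arc that crosses the interior of $Z$ and has both endpoints on $\partial Z$. Add the boundary components containing these endpoints. The resulting graph is essential, since $\Pi_K$ contains the stabilizers of two distinct boundary lines of the universal cover of $Z$.
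\end{example}

\begin{lemma}\label{lem:graph}
Let $\mu$ be a current and $K\subset Z$ an essential graph.
\begin{enumerate}
\item If $Z$ is not a pair of pants, its interior contains a simple curve of $\mu$-length at most $2|K|_\mu$.
\item If $Z$ is a pair of pants $Q$, then $\ell_\mu(\phi_Q)\leq2|K|_\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Pi_K$ is abelian, hence cyclic. Some embedded cycle of $K$ is homotopically non-trivial, and it is not peripheral since $K$ is essential. So $Z$ is not a pair of pants, and (1) follows from Lemma~\ref{lem:metric}(2).

Otherwise, choose a spanning tree of $K$. Two of the remaining edges define non-commuting elements of $\pi_1(Z)$, and these generate a free group of rank two. The union $K_0$ of the tree and the two edges is thus $\pi_1$-injective. A regular neighborhood $W$ of $K_0$, taken after adding collars to $Z$, is a one-holed torus or a pair of pants.

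If $W$ is a one-holed torus, some embedded cycle of $K_0$ is non-separating, and we conclude as before. If $W$ is a pair of pants, each of its boundary curves is non-trivial and runs at most twice over each edge of $K_0$. If one of them is not peripheral in $Z$, we conclude again. If all three are peripheral, then $Z$ is the union of $W$ and three annuli, so $Z$ is a pair of pants $Q$ with spine $K_0$. After removing hanging trees, $K_0$ is a theta graph, a barbell or a wedge of two circles. In each case the three figure eight classes of $Q$ are represented by loops that run at most twice over each edge. This proves (2).
\end{proof}

\subsection{Untwisting}
Let $\Sigma$ be a strip whose axis covers $\gamma_k$, and let $h$ be either generator of its stabilizer. Let $t\colon\Sigma\to\Rb$ be the orthogonal projection to the axis, in an affine coordinate such that $t(hx)=t(x)+1$.

\begin{lemma}\label{lem:untwist}
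There is $T\geq2$ such that, for every reduced current $\mu$ and all $x,y\in\Sigma$ with $t(y)-t(x)\geq T$,
\[d_\mu(x,h^{-m_k}y)<d_\mu(x,y).\]
\end{lemma}

\begin{proof}
Write $m=m_k$, $\beta=\gamma_{N+k}$ and $d=d_\mu$. The idea is to transfer $m$ turns from $[x,y]$ to $\beta$. We may assume that $[x,y]$ does not lie on the axis, where the claim is clear.

Each of the $m$ points of $\beta\cap\gamma_k$ lies on a chord of $\beta$. These subarcs of $\beta$ have disjoint interiors. Lift them to chords $b_1,\dots,b_m$ of $\Sigma$. Their translates under $\langle h\rangle$ are pairwise disjoint, and each separates the two ends of $\Sigma$.

Let $r$ be the signed hyperbolic distance to the axis. It is strictly monotone along each $b_s$, and has at most one critical point on $[x,y]$. So $r$ is strictly monotone on a subsegment $I\subset[x,y]$ along which $t$ increases by at least $T/2$. Take $T$ large compared with the diameters of the $b_s$. Then $I$ contains points $z_1,z_1',\dots,z_m,z_m'$, in this order and different from $x$, such that $z_s$ and $w_s=h^{-1}z_s'$ lie on the same translate of $b_s$.

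Modify $\beta$ by replacing each subarc $[z_s,w_s]$ with the projection of $[z_s,z_s']$, which has the same endpoints in $S$. Orient the $b_s$ by increasing $r$. The replacement adds one turn around $\gamma_k$ to $b_s$, whose sign is that of
\[r(w_s)-r(z_s)=r(z_s')-r(z_s).\]
This sign does not depend on $s$. The new closed path is therefore homotopic to the image of $\beta$ under a left or right Dehn twist along $\gamma_k$, which is another dual of $\gamma_k$. As $\mu$ is reduced, the new path is no shorter than $\beta$. Hence
\[\sum_s d(z_s,w_s)\leq\sum_s d(z_s,z_s').\]

Now make the opposite replacement in the projection of $[x,y]$. The resulting path lifts to a path from $x$ to $h^{-m}y$, and it is no longer than $[x,y]$. It starts with $[x,z_1]\cup[z_1,w_1]$, where $w_1\neq z_1$. The segment $[x,y]$ meets two disjoint lifts of $\beta$, so it is transverse to the one through $z_1$. The path thus has a corner at $z_1$, and Lemma~\ref{lem:metric}(1) gives the strict inequality.
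\end{proof}

\section{Shortest curves of reduced currents}\label{s:finite}

We prove Theorem~\ref{thm:finite} by contradiction, so we study sequences of curves and currents. Fix a non-principal ultrafilter on $\mathbb N$. The words ``almost all'' and all limits in this section refer to it. A sequence with finitely many values is constant for almost all $n$. A sequence of points is \emph{bounded} if almost all its terms lie in one compact set.

Fix also a sequence of reduced currents $\mu_n$. We write $d_n$, $\ell_n$ and $|\cdot|_n$ for the associated distances and lengths.

\subsection{Wandering segments}

\begin{definition}
A sequence $(\eta_n)$ of admissible segments is \emph{wandering of type} $J\subset\{1,\dots,N\}$ if:
\begin{itemize}
\item the number of chords of $\eta_n$ tends to infinity;
\item for $k\in J$, the number of crossings of $\eta_n$ with $\gamma_k$ tends to infinity;
\item for $k\notin J$, almost all $\eta_n$ are disjoint from $\gamma_k$.
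\end{itemize}
The set $J$ may be empty.
\end{definition}

\begin{lemma}\label{lem:cut}
Let $(\eta_n)$ be a sequence of admissible segments. Almost all $\eta_n$ can be subdivided into a fixed number of admissible segments $\eta_{1,n},\dots,\eta_{p,n}$ so that each sequence $(\eta_{j,n})_n$ is wandering or consists of chords.
\end{lemma}

\begin{proof}
We use induction on the number of pants curves that are crossed by almost all $\eta_n$. If one of them is crossed a bounded number of times, cut out the chords that cross it. This leaves a bounded number of segments, to which the induction hypothesis applies. If there is no such curve, then either the sequence is wandering, or $\eta_n$ consists of a bounded number of chords.
\end{proof}

The key estimate says that a wandering segment is much longer than any bounded path in the region that it explores.

\begin{proposition}\label{prop:wander}
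Let $(\eta_n)$ be wandering of type $J$. Suppose that almost all $\eta_n$ lie in the same component $\Omega$ of the complement in $\Hb$ of the lifts of the pants curves $\gamma_k$, $k\notin J$. Then, for all bounded sequences $(x_n)$ and $(y_n)$ in $\Omega\cap\tPhi$,
\[\frac{d_n(x_n,y_n)}{|\eta_n|_n}\longrightarrow0.\]
\end{proposition}

Call a sequence of numbers \emph{negligible} if its ratio to $|\eta_n|_n$ tends to $0$. We will use the pigeonhole principle in the following form. If a segment or a closed geodesic carries $M$ marked points, and $q=\lfloor\sqrt M\rfloor$, then some subarc contains $q$ of them and has at most $1/q$ of the total $\mu_n$-length. In particular, if the number of marked points on $\eta_n$ tends to infinity, the same holds on subsegments of negligible length.

To prove Proposition~\ref{prop:wander}, we use two lemmas, stated under its hypotheses.

\begin{lemma}\label{lem:cuffs}
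For every $k\in J$, the sequence $\ell_n(\gamma_k)$ is negligible.
\end{lemma}

\begin{proof}
We use induction on $k$. Put $E_n=\sum_{j\in J,\,j<k}\ell_n(\gamma_j)$, which is negligible by the induction hypothesis. Cut $S$ along the pants curves $\gamma_j$ with $j<k$ or $j\notin J$, and let $Z$ be the component containing $\gamma_k$. It is not a pair of pants, and every simple curve in its interior belongs to $\Ac_k$. Since $\mu_n$ is reduced, Lemma~\ref{lem:graph}(1) gives
\begin{equation}\label{eq:reduced}
\ell_n(\gamma_k)\leq2|K|_n\quad\text{for every essential graph }K\subset Z.
\end{equation}

Choose subsegments $\eta_n'\subset\eta_n$ of negligible length that cross $\gamma_k$ a number $M_n\to\infty$ of times. Cut $\eta_n'$ at its crossings with the $\gamma_j$, $j<k$. Only indices $j\in J$ occur, and the pieces that meet $\gamma_k$ lie in $Z$. If one of these pieces has both endpoints on $\partial Z$, Example~\ref{ex:arc} provides an essential graph of length at most $|\eta_n'|_n+2E_n$.

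Otherwise only the first and last pieces can meet $\gamma_k$. One of them then crosses it at least $M_n/4$ times in the same direction. Two of these crossings are joined by an arc $\sigma\subset\gamma_k$, possibly a point, with $|\sigma|_n\leq4\ell_n(\gamma_k)/M_n$. Let $K$ be the union of the piece and $\sigma$.

We claim that $K$ is essential. At the two crossings, a lift of the piece enters half-planes $H_1\supsetneq H_2$ bounded by lifts of $\gamma_k$. Follow the piece from the first crossing to the second and return along $\sigma$. Since the directions of crossing agree, this loop represents an element $a\in\Gamma$ with $aH_1=H_2$. The axis of $a$ therefore crosses $\partial H_1$. As the boundary curves of $Z$ do not cross $\gamma_k$, the claim follows.

In both cases, \eqref{eq:reduced} yields
\[\ell_n(\gamma_k)\leq2|\eta_n'|_n+4E_n+\frac8{M_n}\ell_n(\gamma_k),\]
so $\ell_n(\gamma_k)$ is negligible.
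\end{proof}

\begin{lemma}\label{lem:eights}
If a pair of pants $Q$ has a lift whose interior lies in $\Omega$, then $\ell_n(\phi_Q)$ is negligible.
\end{lemma}

\begin{proof}
Suppose first that $J\neq\emptyset$. Then $Q$ is adjacent to some $\gamma_k$ with $k\in J$. Take subsegments of negligible length that cross $\gamma_k$ three times. On either side of the middle crossing, they run completely through the adjacent pair of pants. Hence they contain an arc in $Q$ whose endpoints lie on curves $\gamma_j$ with $j\in J$. We conclude by Example~\ref{ex:arc}, Lemma~\ref{lem:graph}(2) and Lemma~\ref{lem:cuffs}.

Suppose now that $J=\emptyset$, so that $\eta_n$ stays in $Q$. Apply the pigeonhole principle first to $\eta_n$ and then to $\phi_Q$. We obtain subsegments $\eta_n'$ of negligible length, integers $q_n\to\infty$, and subarcs $\sigma_n$ of $\phi_Q$ with $|\sigma_n|_n\leq\ell_n(\phi_Q)/q_n$, such that $\eta_n'$ meets $\sigma_n$ at least $q_n$ times.

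We claim that $K_n=\eta_n'\cup\sigma_n\subset Q$ is essential for almost all $n$. If it is not, the component of its preimage in $\Hb$ that contains $\eta_n'$ has stabilizer contained in $\langle h\rangle$, where $h$ generates the stabilizer of a lift $\xi$ of a pants curve. Each lift of $\sigma_n$ meets $\eta_n'$ at most once. So $\eta_n'$ meets at least $q_n$ translates of one lift of $\sigma_n$ under $\langle h\rangle$.

These translates lie in $\tPhi$, hence outside the $w$-neighborhood of $\xi$, for some $w>0$ that depends only on $\mk$ and $\Phi$. The part of $\eta_n'$ outside this convex neighborhood consists of at most two segments. Their orthogonal projections to $\xi$ have length bounded in terms of $w$. The projection of a lift of $\sigma_n$ also has bounded length. Thus $\eta_n'$ meets only a bounded number of the translates, which proves the claim.

Lemma~\ref{lem:graph}(2) now gives $\ell_n(\phi_Q)\leq2|\eta_n'|_n+2\ell_n(\phi_Q)/q_n$, and the lemma follows.
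\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wander}]
Call two bounded sequences \emph{close} if their $d_n$-distance is negligible. This is an equivalence relation. A bounded sequence in $\Omega\cap\tPhi$ lies in a single component of $\tPhi$ for almost all $n$. Two bounded sequences in the same component are joined by a bounded number of its edges, so they are close by Lemma~\ref{lem:eights}.

Any two components of $\tPhi$ in $\Omega$ are connected by a finite chain of strips whose axes cover curves $\gamma_k$ with $k\in J$. It is thus enough to find close bounded sequences on the two sides of one such strip $\Sigma$.

The number of chords of $\eta_n$ that cross $\gamma_k$ tends to infinity, so the shortest of them has negligible length. Translate it by $\Gamma$ to a chord $[u_n,v_n]$ of $\Sigma$ with $(u_n)$ bounded. Apply Lemma~\ref{lem:untwist} repeatedly, with one or the other generator $h$. We obtain $v_n'\in\langle h\rangle v_n$ such that $|t(v_n')-t(u_n)|$ is bounded and $d_n(u_n,v_n')\leq d_n(u_n,v_n)$. The sequences $(u_n)$ and $(v_n')$ are bounded, close, and on opposite sides of $\Sigma$.
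\end{proof}

\subsection{Finiteness of shortest curves}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Suppose that there are distinct curves $c_n\in A$ and reduced currents $\mu_n$ such that $c_n$ minimizes $\ell_n$ on $A$. We will find $i$ and $n$ with $\ell_n(c_i)<\ell_n(c_n)$.

We may assume that no $c_n$ is a pants curve or one of the $\phi_Q$. One period of $c_n$ then lifts to an admissible segment. Subdivide it as in Lemma~\ref{lem:cut}, at points
\[g_{0,n}z_{0,n},\ \dots,\ g_{p,n}z_{p,n},\]
where $g_{j,n}\in\Gamma$, the $z_{j,n}$ lie in a fixed compact subset of $\tPhi$, and $z_{p,n}=z_{0,n}$. Put $a_{j,n}=g_{j-1,n}^{-1}g_{j,n}$. The product $a_{1,n}\cdots a_{p,n}$ represents $c_n$. By Lemma~\ref{lem:metric}(2),
\begin{equation}\label{eq:compare}
\ell_n(c_i)\leq\sum_{j=1}^p d_n(z_{j-1,n},\,a_{j,i}z_{j,n}),\quad\text{with equality when }i=n.
\end{equation}

Fix $j$, and write $x_n=z_{j-1,n}$, $y_n=z_{j,n}$ and $a_n=a_{j,n}$. We claim that either $a_n$ is constant for almost all $n$, or almost every $i$ satisfies
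\begin{equation}\label{eq:claim}
d_n(x_n,a_iy_n)<d_n(x_n,a_ny_n)\quad\text{for almost all }n.
\end{equation}

Suppose that the segments $[x_n,a_ny_n]$ are wandering of type $J$. Let $\Omega_n$ be the component containing $[x_n,a_ny_n]$ of the complement of the lifts of the pants curves $\gamma_k$, $k\notin J$. We have $x_n\in\Omega_n$ and $y_n\in a_n^{-1}\Omega_n$, and only finitely many components meet a given compact set. So $\Omega_n=\Omega$ and $a_n^{-1}\Omega$ are both constant for almost all $n$. For almost every $i$, the sequence $(a_iy_n)_n$ is therefore bounded in $\Omega\cap\tPhi$. Proposition~\ref{prop:wander} gives \eqref{eq:claim}.

Suppose that the segments $[x_n,a_ny_n]$ are chords. In the same way, almost all of them lie in one strip $\Sigma$, and $a_n^{-1}\Sigma$ is constant for almost all $n$. Thus $a_n=h^{e_n}a$, where $a\in\Gamma$ is fixed and $h$ generates the stabilizer of $\Sigma$. Unless $a_n$ is constant for almost all $n$, we can choose $h$ so that $e_n\to+\infty$. Almost all $e_n$ have the same parity. The sequences $(x_n)$ and $(ay_n)$ are bounded in $\Sigma$, so there is $e_*$ such that
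\[t(h^eay_n)-t(x_n)\geq T\quad\text{for all }e\geq e_*\text{ and almost all }n.\]
If $e_*\leq e_i<e_n$ and $e_n-e_i$ is even, repeated use of Lemma~\ref{lem:untwist} gives the inequality in \eqref{eq:claim}. This proves the claim.

The curves $c_n$ are distinct, so the second alternative of the claim holds for at least one $j$. For almost every $i$, \eqref{eq:compare} then gives $\ell_n(c_i)<\ell_n(c_n)$ for almost all $n$. This is the desired contradiction.
\end{proof}

\subsection{A semi-algebraic fundamental set}

\begin{corollary}\label{coro:domain}
Let $\mk$ be a marking for which some current is reduced.
\begin{enumerate}
\item There are finite sets $\Ac_k^0\subset\Ac_k$ such that a current $\mu$ is reduced for $\mk$ if and only if $\ell_\mu(\gamma_k)\leq\ell_\mu(c)$ for all $k\leq2N$ and $c\in\Ac_k^0$.
\item There are only finitely many markings $\mk'$ such that some current is reduced for both $\mk$ and $\mk'$.
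\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $\Ac_k^0$ be the finite set that Theorem~\ref{thm:finite} associates to $\Ac_k$. Let $\mu$ satisfy the stated inequalities, let $\nu_0$ be reduced, and put $\nu_s=(1-s)\nu_0+s\mu$. Every $\nu_s$ with $s\in[0,1]$ satisfies these inequalities. The parameters for which $\nu_s$ is reduced form a closed interval $[0,s_0]$.

Suppose that $s_0<1$. No element of $\Ac_k\setminus\Ac_k^0$ is shortest in $\Ac_k$ for $\nu_{s_0}$. By Lemma~\ref{lem:metric}(3), there is $\varepsilon>0$ such that $\ell_{\nu_{s_0}}\geq(1+\varepsilon)\ell_{\nu_{s_0}}(\gamma_k)$ on $\Ac_k\setminus\Ac_k^0$, for every $k$. For $s\geq s_0$ we have $\nu_s\geq\frac{1-s}{1-s_0}\nu_{s_0}$, while $\ell_{\nu_s}(\gamma_k)$ is continuous in $s$. So $\nu_s$ is still reduced for $s$ slightly larger than $s_0$, a contradiction. Hence $\mu=\nu_1$ is reduced.

(2) The $k$-th curve of $\mk'$ is a shortest element of a set determined by the previous ones. By Theorem~\ref{thm:finite} and induction on $k$, there are finitely many possibilities for it.
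\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:siegel}]
Choose representatives $\mk_1,\dots,\mk_l$ of the orbits of markings under $\Out(\Gamma)$. Let $\Rc$ be the set of $\rho\in\Pos_\Theta(\Gamma,G)$ such that $\mu_\rho$ is reduced for one of them. It is semi-algebraic by Proposition~\ref{prop:positive} and Corollary~\ref{coro:domain}(1).

Since $\ell_{\rho\circ f}=\ell_\rho\circ f$, the current $\mu_{\rho\circ f}$ is reduced for $\mk$ exactly when $\mu_\rho$ is reduced for $f(\mk)$. Every current is reduced for some marking, which gives (1). Markings have finite stabilizers, so (2) follows from Corollary~\ref{coro:domain}(2).
\end{proof}

\section{Isospectral representations}\label{s:iso}

We now combine Theorem~\ref{thm:finite} with the Noetherian property. Throughout this section, $\Rc$ is the set constructed in the proof of Theorem~\ref{thm:siegel}.

\subsection{Finitely many permutations}

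\begin{proposition}\label{prop:permutations}
For every $A\subset\Cc$ there are permutations $\pi_1,\dots,\pi_r$ of $A$ such that every $A$-isospectral pair $(\rho,\sigma)\in\Rc\times\Rc$ satisfies $\ell_\rho=\ell_\sigma\circ\pi_i$ on $A$ for some $i$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:noether}, the set of these pairs is a finite union of subsets that are irreducible for the Nash topology of $\Rc\times\Rc$. It suffices to find one permutation for each such subset $I$.

By Zorn's lemma, there is a maximal bijection $\pi\colon B\to B'$ between subsets of $A$ such that
\[\ell_\rho(c)=\ell_\sigma(\pi(c))\quad\text{for all }c\in B\text{ and }(\rho,\sigma)\in I.\]
Let $(\rho,\sigma)\in I$. All multiplicities are finite by Lemma~\ref{lem:metric}(3), so we may cancel the matched lengths. The values of $\ell_\rho$ on $A\setminus B$ and those of $\ell_\sigma$ on $A\setminus B'$ thus form the same multiset. If one of these two sets is empty, so is the other, and $\pi$ is the required permutation.

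Otherwise, the two multisets have the same minimum. Apply Theorem~\ref{thm:finite} to $A\setminus B$ and $A\setminus B'$, for each of the markings $\mk_1,\dots,\mk_l$. The two minima are attained in finite sets $F\subset A\setminus B$ and $F'\subset A\setminus B'$ that do not depend on $(\rho,\sigma)$. Hence
\[I\subset\bigcup_{(c,c')\in F\times F'}\{(\rho,\sigma)\mid\ell_\rho(c)=\ell_\sigma(c')\}.\]
The sets on the right are closed in the Nash topology by Proposition~\ref{prop:positive}(2). Being irreducible, $I$ lies in one of them. We can then extend $\pi$ by $c\mapsto c'$, which contradicts its maximality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Since $A$ is invariant, precomposition with automorphisms preserves $A$-isospectrality. The first assertion thus follows from Theorem~\ref{thm:siegel}(1) and Proposition~\ref{prop:permutations}. For the second, move all members of the family into $\Rc$ and fix one of them, $\sigma$. The length function of any member is then one of the $r$ functions $\ell_\sigma\circ\pi_i$ on $A$.
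\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:components}]
For a permutation $\pi$ of $\Cc$, put
\[I_\pi=\{(\rho,\sigma)\in\Rc\times\Rc\mid\ell_\rho=\ell_\sigma\circ\pi\}.\]
This set is closed in the Nash topology, hence semi-algebraic. By Proposition~\ref{prop:permutations}, the isospectral pairs in $\Rc\times\Rc$ form a finite union of such sets. So do the trivial pairs. Indeed, if $(\rho,\sigma)\in I_f$ with $f\in\Out(\Gamma)$, then $\sigma\circ f\in\Rc$, and Theorem~\ref{thm:siegel}(2) leaves finitely many possibilities for $f$.

The non-trivial isospectral pairs in $\Rc\times\Rc$ therefore form a semi-algebraic set, which has finitely many connected components. By Theorem~\ref{thm:siegel}(1), its continuous image in $\Mc\times\Mc$ is the set of all non-trivial isospectral pairs.
\end{proof}

\subsection{Hitchin representations}
To deduce Theorem~\ref{thm:hitchin}, we need to pass from length functions to representations. The next lemma is known; see \cite{CD} for $d=3$. We include a proof, which follows the method of Dal'Bo--Kim \cite{DK}.

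\begin{lemma}\label{lem:marked}
Let $\rho,\sigma\colon\Gamma\to\PSL_d(\Rb)$ be Hitchin representations with the same Hilbert length function. Then $\rho$ is conjugate in $\PGL_d(\Rb)$ to $\sigma$ or to its contragredient.
\end{lemma}

\begin{proof}
Let $\mathfrak h$ and $\mathfrak h'$ be the Lie algebras of the Zariski closures of the two images. By a theorem of Guichard and Sambarino \cite{Sam}, each is conjugate to one of the following: $\mathfrak{sl}_d(\Rb)$; the principal $\mathfrak{sl}_2(\Rb)$; $\mathfrak{sp}_d(\Rb)$ with $d$ even; $\mathfrak{so}(k,k+1)$ with $d=2k+1$; the split $\mathfrak g_2$ with $d=7$. These algebras are simple and act absolutely irreducibly on $\Rb^d$.

Let $\Gamma_0\subset\Gamma$ be a normal subgroup of finite index such that $(\rho,\sigma)(\Gamma_0)$ has Zariski connected closure, with Lie algebra $\mathfrak l\subset\mathfrak h\oplus\mathfrak h'$. The equality of lengths is a non-trivial linear relation on its Jordan projections. By Benoist \cite{Ben}, the Jordan projections of a Zariski dense subgroup of a semisimple group lie in no hyperplane. So $\mathfrak l\neq\mathfrak h\oplus\mathfrak h'$, and by Goursat's lemma $\mathfrak l$ is the graph of an isomorphism $\mathfrak h\to\mathfrak h'$.

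For a given $d$, isomorphic algebras in the list are conjugate, and only $\mathfrak{sl}_d(\Rb)$ can have a non-trivial diagram automorphism. After conjugating $\sigma$ and possibly replacing it by its contragredient, we may thus assume that $\mathfrak l$ is the diagonal. Then $\rho=\sigma$ on $\Gamma_0$. For every $a\in\Gamma$, the element $\rho(a)^{-1}\sigma(a)$ centralizes $\rho(\Gamma_0)$, hence $\mathfrak h$, and is trivial by Schur's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hitchin}]
Apply Theorem~\ref{thm:families} with $G=\PSL_d(\Rb)$, $\chi=\omega_1$ and $A=\Cc$. Up to $\Out(\Gamma)$, an isospectral family defines at most $r$ Hilbert length functions, where $r$ depends only on $g$ and $d$. By Lemma~\ref{lem:marked}, each of them comes from at most two conjugacy classes of Hitchin representations. We can take $C(g,d)=2r$.
\end{proof}

\begin{thebibliography}{BGLPW}

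\bibitem[BLS26]{BLS} L. Battista, N. Le Quellec and J. Souto, \emph{A theorem of Wolpert, and some variations}, arXiv:2607.12977.

\bibitem[Ben97]{Ben} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).

\bibitem[BGLPW]{BGLPW} J. Beyrer, O. Guichard, F. Labourie, B. Pozzetti and A. Wienhard, \emph{Positivity, cross-ratios, photons, and the Collar Lemma}, arXiv:2409.06294.

\bibitem[BCR98]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[Bon88]{Bon} F. Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem[BCL20]{BCL} M. Bridgeman, R. Canary and F. Labourie, \emph{Simple length rigidity for Hitchin representations}, Adv. Math. 360 (2020).

\bibitem[BCLS15]{BCLS} M. Bridgeman, R. Canary, F. Labourie and A. Sambarino, \emph{The pressure metric for Anosov representations}, Geom. Funct. Anal. 25 (2015).

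\bibitem[BIPP21]{BIPP} M. Burger, A. Iozzi, A. Parreau and M. B. Pozzetti, \emph{Currents, systoles, and compactifications of character varieties}, Proc. Lond. Math. Soc. 123 (2021).

\bibitem[Bus92]{Bus} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CD10]{CD} D. Cooper and K. Delp, \emph{The marked length spectrum of a projective manifold or orbifold}, Proc. Amer. Math. Soc. 138 (2010).

\bibitem[DK00]{DK} F. Dal'Bo and I. Kim, \emph{A criterion of conjugacy for Zariski dense subgroups}, C. R. Acad. Sci. Paris 330 (2000).

\bibitem[Fin26]{Twist} \emph{Finite spectral rigidity for Hitchin representations along Dehn-twist orbits}, preprint, arXiv:2612.30356.

\bibitem[FTWZ26]{FTWZ} X. Flamm, N. Tholozan, T. Wang and T. Zhang, \emph{Positive representations over real closed fields}, arXiv:2601.05102.

\bibitem[FG06]{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

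\bibitem[GLW]{GLW} O. Guichard, F. Labourie and A. Wienhard, \emph{Positivity and representations of surface groups}, arXiv:2106.14584.

\bibitem[GW25]{GW} O. Guichard and A. Wienhard, \emph{Generalizing Lusztig's total positivity}, Invent. Math. 239 (2025).

\bibitem[Lab06]{Lab} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem[MZ19]{MZ} G. Martone and T. Zhang, \emph{Positively ratioed representations}, Comment. Math. Helv. 94 (2019).

\bibitem[Mas96]{Mas} B. Maskit, \emph{A picture of moduli space}, Invent. Math. 126 (1996).

\bibitem[McK72]{McK} H. P. McKean, \emph{Selberg's trace formula as applied to a compact Riemann surface}, Comm. Pure Appl. Math. 25 (1972).

\bibitem[Par18]{Par} H. Parlier, \emph{Interrogating surface length spectra and quantifying isospectrality}, Math. Ann. 370 (2018).

\bibitem[Sam24]{Sam} A. Sambarino, \emph{Infinitesimal Zariski closures of positive representations}, J. Differential Geom. 128 (2024).

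\bibitem[Sch97]{Sch} A. Schiemann, \emph{Ternary positive definite quadratic forms are determined by their theta series}, Math. Ann. 308 (1997).

\bibitem[Sun85]{Sun} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. 121 (1985).

\bibitem[Tho17]{Tho} N. Tholozan, \emph{Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into $\mathrm{PSL}(3,\mathbb R)$}, Duke Math. J. 166 (2017).

\bibitem[Tit71]{Tit} J. Tits, \emph{Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps quelconque}, J. Reine Angew. Math. 247 (1971).

\bibitem[Vig80]{Vig} M.-F. Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. 112 (1980).

\bibitem[Wol79]{Wol} S. Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. 109 (1979).

\bibitem[Zha15]{Zha} T. Zhang, \emph{Degeneration of Hitchin representations along internal sequences}, Geom. Funct. Anal. 25 (2015).

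\end{thebibliography}

\end{document}
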